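# CRITICAL POINTS ON THE BOUNDARIES OF ATTRACTING AND PARABOLIC BASINS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $U$ be an invariant, simply connected, attracting or parabolic Fatou component of a rational map. We prove that if the boundary of $U$ is not locally connected, then it contains a recurrent critical point. The proof rests on a form of Mañé's theorem in which only the critical points lying on a given invariant set matter.

## 1. INTRODUCTION

Let $f$ be a rational map of degree $d\ge 2$, with Julia set $J$. An *invariant set* will mean a nonempty compact set $\Lambda\subset J$, other than the whole sphere, such that $f(\Lambda)\subset\Lambda$. The main example is the boundary of a Fatou component $U$ with $f(U)=U$. We call such a component a *basin* if it is superattracting, attracting or parabolic.

The boundary of a simply connected basin need not be locally connected, as the basin of infinity of a quadratic polynomial with a Cremer point shows. The responsibility lies with the *recurrent* critical points, those that belong to their own $\omega$-limit sets. The basic result is the following [M2].

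**Theorem** (Mañé, 1993). *Suppose that $y\in J$ is not a parabolic periodic point and does not belong to the $\omega$-limit set of a recurrent critical point. Then there is a disk $D$ about $y$ such that the components of $f^{-n}(D)$ are mapped onto $D$ with bounded degree, and their diameters tend to zero uniformly as $n\to\infty$.*

This theorem tells us where a critical orbit accumulates, but not where the critical point is. It gives no information when one critical orbit is dense in $J$, even if that orbit never meets $\partial U$. The following question seems to have remained open.

**Question.** If the boundary of a simply connected basin is not locally connected, must it contain a critical point?

Carleson, Jones and Yoccoz [CJY] and Tan and Yin [TY] prove local connectivity under assumptions on all the critical points in $J$. Roesch and Yin [RY] treat the bounded basins of polynomials, and Qiu, Wang and Yin [QWY] treat McMullen maps. The last two papers use puzzles, which are not available for a general rational map. In one real dimension, Mañé [M1] does need only that the invariant set itself contain no critical point. There the obstructions to expansion are nonrepelling cycles and irrational rotations.

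The injectivity statement in Theorem 1 below is suggested by the work of Rogers [R1, R2] on polynomial Siegel disks. His idea is that the absence of critical points on an invariant continuum should force the map to be injective there. We carry this idea over to invariant sets that come with no rotation number. We show that injectivity holds as soon as Mañé's conclusion fails.

Say that $f$ is *shrinking along* $\Lambda$ if every $y\in\Lambda$ that is not a parabolic periodic point is the center of a disk $D$ with the following property. The components of $f^{-n}(D)$ *that meet $\Lambda$* are mapped onto $D$ with bounded degree, and their diameters tend to zero uniformly as $n\to\infty$.

**Theorem 1.** *Let $\Lambda$ be an invariant set that contains no recurrent critical point. Suppose that $\Lambda$ is connected or is the $\omega$-limit set of a point. If $f$ is not shrinking along $\Lambda$, then $f^{q_n}$ converges uniformly to the identity on $\Lambda$ for some sequence $q_n\to\infty$. In particular, $f$ is then injective on $\Lambda$.*

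This leads to the answer to the Question.

**Theorem 2.** *If the boundary of a simply connected basin of a rational map is not locally connected, then it contains a recurrent critical point.*

**Comments.** Nothing is assumed about the critical points off $\Lambda$, and parabolic points are allowed. Periodic basins are covered by passing to an iterate.

The convergence in Theorem 1 was discovered for hedgehogs by Pérez-Marco [P]. The recent a priori bounds of Dudko, Luo and Zhang [DLZ] likewise concern sets attached to a neutral fixed point. Here no such point is given.

Lemma 1 below is the standard bounded degree argument of [M2, CJY]. The use of the linear bound on the number of critical values of $f^n$ goes back at least to Lyubich [L]. Related arguments for enlarging pullbacks appear in [LPS]. The integral in Lemma 5 is the one that defines the holomorphic fixed point index. We use the Koebe theorems freely, as well as the local theory of parabolic points [Mi, §10].

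## 2. Pullbacks along invariant sets

Theorem 1 is a consequence of the following result, which is proved in Sections 2–4. Throughout these sections $\Lambda$ is an invariant set containing no recurrent critical point, and coordinates are chosen so that $\infty\notin\Lambda$.

**Dichotomy Theorem.** *At least one of the following holds:*

(1) *$f$ is shrinking along $\Lambda$, or*

(2) *for every $\varepsilon>0$ there are an integer $q>1/\varepsilon$ and a nonempty, relatively open and closed set $G\subset\Lambda$ such that $f(G)\subset G$ and $|f^q(x)-x|\le\varepsilon$ for all $x\in G$.*

The hypothesis on $\Lambda$ passes to iterates, because the orbit of a recurrent critical point of $f^k$ contains a recurrent critical point of $f$.

We write $x_j=f^j(x)$. A *univalent* map is injective and holomorphic with values in $\mathbf C$. By [Mi, Corollary 14.2] and compactness, for each $s>0$ there is $N(s)$ such that
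$$f^n(D(x,s))\supset J\qquad(x\in\Lambda,\ n\ge N(s)).\tag{2.1}$$

Choose $\delta_1>0$ with the following two properties.

* The $\delta_1$-neighborhood of $\Lambda$ contains no pole, and no critical point outside $\Lambda$.
* We have $|f^n(c)-c|>2\delta_1$ for all $n\ge1$ and all critical points $c\in\Lambda$.

Choose $\delta<\delta_1$ so that no disk of radius $\delta$ contains $J$, and so that for $x\in\Lambda$ the component of $f^{-1}(D(x_1,\delta))$ containing $x$ lies in $D(x,\delta_1)$. Any smaller $\delta$ will also do.

Given a pair $(x,n)$ with $x\in\Lambda$, and given $0\le j\le n$, let $\Omega_j(r)$ be the component of $f^{-(n-j)}(D(x_n,r))$ containing $x_j$. The radius $r$ is *safe for* $(x,n)$ if $\Omega_j(r)\subset D(x_j,\delta)$ for all $0\le j\le n$. Put $m=d^{2d-2}$. We call $\Omega_0(r)$ *tame* if $r\le\delta$ and $\Omega_0(r)$ is a simply connected subset of $\mathbf C$ on which $f^n$ has degree at most $m$.

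**Lemma 1.** (a) *If $r$ is safe for $(x_1,n-1)$, then $\Omega_0(r)$ is tame, and at most $2d-2$ of the sets $\Omega_0(r),\dots,\Omega_{n-1}(r)$ contain a critical point.*

(b) *There are nondecreasing functions $\kappa$ and $\eta$, both tending to $0$ at $0$, with the following property. If $\Omega_0(r)$ is tame and has conformal radius $a$ at $x$, then $a\le\eta(r)$ and*
$$D(x,\theta a/4)\subset\Omega_0(\theta r)\subset D(x,\kappa(\theta)a)\qquad(0<\theta<1).$$
*Moreover, $a\to0$ as $n\to\infty$, uniformly in $x$ and $r$.*

*Proof.* (a) Each $\Omega_j(r)$ lies in $D(x_j,\delta_1)$, where $f$ has no pole. By the argument principle and descending induction, each is simply connected. If a critical point $c$ belonged to $\Omega_i(r)\cap\Omega_j(r)$ with $i<j$, then $\Omega_j(r)$ would contain both $c$ and $f^{j-i}(c)$. This is contrary to the choice of $\delta_1$. The count and the degree bound follow.

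(b) Let $\psi:\mathbf D\to\Omega_0(r)$ be conformal with $\psi(0)=x$. Then $B=(f^n\circ\psi-x_n)/r$ is a Blaschke product of degree at most $m$ with $B(0)=0$. The Schwarz lemma and the one-quarter theorem give the first inclusion.

If $|B(z)|<\theta$, then $z$ is within pseudohyperbolic distance $\theta^{1/m}$ of a zero of $B$. So the component of $\{|B|<\theta\}$ containing $0$ has hyperbolic diameter bounded in terms of $\theta$ and $m$, and the bound tends to $0$ with $\theta$. The growth theorem gives the second inclusion.

Finally, $f^n(D(x,a/4))\subset D(x_n,r)$. If $a\ge4s$, then $n<N(s)$ by (2.1). For these finitely many $n$, compactness bounds $r$ from below in terms of $s$. ∎

A finite indexed family of disks $D(z_i,r_i)$ is *$A$-sparse* if, for all $z\in\mathbf C$ and $t>0$, at most $A$ indices satisfy both $t\le r_i<2t$ and $|z_i-z|<t$. Multiplying all the radii by $K\ge1$ gives a $CK^2A$-sparse family, where $C$ is absolute.

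**Lemma 2.** *Given $A,L\ge1$, there is $c\in(0,1/2)$ with the following property. For every $A$-sparse family of $k$ disks $D(z_i,r_i)$ and every set $V\subset\mathbf C$ of at most $Lk$ points, there are an index $i$ and a radius $R\in[r_i,2r_i]$ such that the annulus $R\le|z-z_i|\le(1+c)R$ misses $V$.*

*Proof.* List the points of $V$ so that each is as far as possible from the set of its predecessors. Let $w(v)$ be that distance, with $w=\infty$ for the first point. Then $w$ is nonincreasing along the list. For each $t>0$ the set $\{w\ge t\}$ is $t$-separated, and every point of $V$ is at distance less than $t$ from it.

Fix a small $\theta>0$. Let $n_i$ be the number of points $v\in V\cap D(z_i,4r_i)$ with $\theta r_i\le w(v)<r_i$. An index $i$ that counts a given $v$ satisfies $w(v)<r_i\le w(v)/\theta$ and $|z_i-v|<4r_i$. By sparseness there are at most $CA\log(2/\theta)$ such indices. Hence $n_i\le CAL\log(2/\theta)$ for some $i$.

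The disk $D(z_i,4r_i)$ contains boundedly many points with $w\ge r_i$. So $V\cap D(z_i,3r_i)$ is covered by $n\le C'AL\log(2/\theta)$ disks of radius $\theta r_i$. Choose $\theta$, depending only on $A$ and $L$, so that $4n\theta<1$. Then some circle about $z_i$ of radius $R\in[r_i,2r_i]$ stays at distance at least $2\theta r_i$ from the centers of these disks. Take $c=\theta/4$. ∎

The next lemma disposes of the critical points off $\Lambda$.

**Lemma 3.** *Given $A,L\ge1$, there is $\sigma>0$ with the following property. Every $A$-sparse family of $k$ disks, with centers in $\Lambda$ and radii at most $\sigma$, contains a disk $D(z,r)$ such that $r$ is safe for every pair $(x,n)$ with $x_n=z$ and $n\le Lk$.*

*Proof.* Let $V$ consist of the finite points $f^i(v)$, where $1\le i\le Lk$ and $v$ is a critical point or $\infty$. It has at most $(2d-1)Lk$ points. Lemma 2 provides a disk $D(z,r)$ of the family and radii $R\in[r,2r]$ and $R'=(1+c)R$. We may assume $3\sigma<\delta$.

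We show by induction on $n$ that $R$ is safe for all the pairs in question. The case $n=0$ is clear. Suppose that $R$ is safe for $(x_1,n-1)$, so that $\Omega_0(R)$ is tame. The closed annulus between the radii $R$ and $R'$ contains neither a critical value of $f^n$ nor $f^n(\infty)$. Thus $\Omega_0(R')$ is obtained from $\Omega_0(R)$ by adding a collar in $\mathbf C$, and the degree does not change. So $\Omega_0(R')$ is tame, and Lemma 1(b) gives
$$\Omega_0(R)\subset D\bigl(x,\ \kappa(1/(1+c))\,\eta(3\sigma)\bigr).$$
This disk lies in $D(x,\delta)$ if $\sigma$ is small in terms of $c$. ∎

## 3. Close returns

A *$\beta$-return at* $y\in\Lambda$ consists of a time $\ell\ge1$ and a radius $0<\rho\le1$ such that $f,\dots,f^\ell$ are univalent on $D(y,\rho)$ and
$$|f^\ell(y)-y|\le\beta\rho,\qquad |(f^\ell)'(y)-1|\le\beta .$$
Let $P$ be the finite set of parabolic periodic points in $\Lambda$. If $P$ is empty, we take distances to $P$ to be infinite.

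**Proposition.** *If $f$ is not shrinking along $\Lambda$, then there is a compact set $Y\subset\Lambda\setminus P$ such that for every $\beta>0$ there is a $\beta$-return at some point of $Y$.*

*Proof.* We may replace $f$ by an iterate $f^k$. Indeed, shrinking for $f^k$ implies shrinking for $f$. Moreover, the returns constructed below keep $D(y,\rho)$ within $\delta$ of $\Lambda$, so for small $\delta$ they are returns for the original map as well.

Thus we assume that each $b\in P$ is fixed with multiplier $1$. We take $\delta<1$ so small that the disks $D(b,3\delta)$ are disjoint and $f$ is univalent on them. Let $g$ be the local inverse of $f$ fixing $b$.

There are constants $c_0,s>0$, with $s<\delta$, such that for $y\in J$ with $0<|y-b|\le2s$,
$$|g'|\le\frac{|g(y)-b|}{|y-b|}\le1\quad\text{on }D(y,c_0|y-b|).\tag{3.1}$$
To see this, put $b=0$ and write $g(z)=z-\alpha z^{\nu+1}+\cdots$. Since $J$ is tangent to the repelling directions, $\arg(\alpha y^\nu)\to0$ as $y\to0$ in $J$. So $|g(y)/y|=1-(1+o(1))|\alpha y^\nu|$. On the other hand, $|g'|\le1-\frac32|\alpha y^\nu|$ on the disk when $c_0$ and $y$ are small.

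We also take $s$ so small that $f(D(b,s))\subset D(b,2s)$. Put $\Lambda_0=\{y\in\Lambda:\operatorname{dist}(y,P)\ge s\}$.

For $r\le\delta$, let $n(r)$ be the least $n$ such that $r$ fails to be safe for some pair $(x,n)$ with $x_n\in\Lambda_0$. Suppose that $n(r)=\infty$ for some $r$. Then Lemma 1 gives the shrinking property at every point of $\Lambda$ at distance at least $2s$ from $P$. So, after decreasing $s$, we may assume that $n(r)$ is finite for all $r$. Clearly $1\le n(2r)\le n(r)$.

*A minimal offender.* For each small $r$, put $n=n(r)$ and fix a pair $(x,n)$ with $x_n\in\Lambda_0$ for which $r$ is not safe. Let
$$I=\{j:\ n-n(2r)<j\le n\}.$$
For $j\in I$ the radius $2r$ is safe for $(x_j,n-j)$. Let $a_j$ be the conformal radius of $\Omega_j(2r)$ at $x_j$. Let $r_j$ be the radius of the smallest disk about $x_j$ containing $\Omega_j(r)$. By Lemma 1,
$$a_j/8\le r_j\le\kappa(1/2)a_j\le\kappa(1/2)\eta(2r).\tag{3.2}$$
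Since $r$ is not safe for $(x,n)$,
$$r_j\text{ is not safe for }(x,j)\qquad(j\in I).\tag{3.3}$$

We claim that $r_j\ge(r/C)^d$ for all $j\in I$, with $C$ independent of $r$. If $x_j\in\Lambda_0$, then $r_j\ge r$. This is trivial for $j=n$, and otherwise it follows from (3.3) and the minimality of $n$.

Now let $x_j\in D(b,s)$, and let $k>j$ be the first later time with $x_k\in\Lambda_0$. For small $r$ we have $r_k\le c_0s$ by (3.2). So (3.1) gives $r_j\le c_0|x_j-b|$. Pull $D(x_j,r_j)$ further back. As long as the points $x_i$ stay outside $\Lambda_0$, the branch used is $g$, and by (3.1) the pullback lies in $D(x_i,r_j)$. By (3.3), this cannot continue down to $i=0$. At the first index $i$ reached with $x_i\in\Lambda_0$, the pullback lies in $D(x_i,Cr_j^{1/d})$. Then $Cr_j^{1/d}\ge r$, by (3.3) and the minimality of $n$. This proves the claim.

*The disks must crowd.* Let $\mathcal F_r$ be the family of disks $D(x_j,r_j)$, $j\in I$. Suppose that there is an $A$ such that $\mathcal F_r$ is $A$-sparse for all small $r$. Counting the disks at each dyadic scale and using the claim, we get
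$$n(2r)=|I|\le C'Ar^{-2d}.$$
Put $L=4^d+1$. This polynomial bound forces $n(r)\le Ln(2r)$ for arbitrarily small $r$. For such $r$, Lemma 3 applies by (3.2) and contradicts (3.3).

Hence for every $A$ there are $r$, $z$ and $t$ such that more than $A$ indices $j\in I$ satisfy $t\le r_j<2t$ and $|x_j-z|<t$. By Lemma 1(a), the interval $I$ splits into at most $2d-1$ intervals within which the maps $f:\Omega_j(2r)\to\Omega_{j+1}(2r)$ are conformal. One of these contains more than $A/(2d-1)$ of our indices. On it choose conformal maps $\psi_j:\mathbf D\to\Omega_j(2r)$ with $\psi_j(0)=x_j$ and $\psi_{j+1}=f\circ\psi_j$.

By (3.2), the pairs $((x_j-z)/t,\ \psi_j'(0)/t)$ belonging to our indices lie in a fixed compact subset of $\mathbf C\times\mathbf C^*$. If $A$ is large, two of them, with indices $i<j$, are as close as we please. This gives a $\beta$-return at $x_i$ with $\ell=j-i$ and $\rho=a_i/4$, because $(f^\ell)'(x_i)=\psi_j'(0)/\psi_i'(0)$.

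*Moving away from $P$.* Let $k\ge0$ be least such that $x_{i+k}$ or $x_{j+k}$ lies in $\Lambda_0$. Then $j+k\le n$. For $j\le h<j+k$ the set $\Omega_h(2r)$ lies in some $D(b,3\delta)$, so $f^{\ell+k}$ is univalent on $\Omega_i(2r)$. Apply the Koebe theorems to $f^k$ on $D(x_i,\rho)$, and use $f^\ell\circ f^k=f^k\circ f^\ell$. We obtain an $O(\beta)$-return at $x_{i+k}$, with time $\ell$ and radius $\rho|(f^k)'(x_i)|/4$. For small $\beta$ this point is at distance at least $s/2$ from $P$. ∎

## 4. Injectivity on invariant sets

We now spread one close return over an open and closed part of $\Lambda$. Fix a small $\varepsilon>0$. Constants implied by $O(\cdot)$ depend only on $d$. For an integer $q$, to be chosen at the end, define the rational functions
$$F=f^q,\qquad u(z)=F(z)-z,\qquad T_p(z)=\frac{f^p(z)-z}{u(z)}\quad(0<p<q).$$
Let $S$ be the set of $z\in\mathbf C$ such that, on the closed disk of radius $|u(z)|/\varepsilon$ about $z$, the maps $f,\dots,f^q$ have no poles and $|u'|<2\varepsilon^2$. The disk may be a single point. The set $S$ is open.

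**Lemma 4.** *Let $z\in S$ and $0\le j\le2dq$. Put $t=|u(z)|$ and $r_j=t|(f^j)'(z)|$.*

(a) *If $t>0$, then $F$ is injective on $D(z_j,10r_j)$, and on this disk $u=(1+O(\varepsilon))(f^j)'(z)u(z)$.*

(b) *If $|T_p(z)|<2$ or $|T_p(z_j)|<2$, then $T_p(z_j)=T_p(z)+O(\varepsilon)$.*

*Proof.* By continuity we may assume $t>0$. On $D(z,t/\varepsilon)$ the map $F$ is injective and $|u-u(z)|\le2\varepsilon t$. So on $D(z,t/(2\varepsilon))$ we have $F^k(w)=w+ku(z)+O(\varepsilon t)$ for $k\le2d+1$, and $f^i$ is univalent there for $i\le(2d+1)q$. For these $i$ the distortion theorem gives
$$f^i(w)-f^i(w')=(1+O(\varepsilon))(f^i)'(z)(w-w')\qquad(w,w'\in D(z,20dt)).\tag{4.1}$$
In particular $f^j(D(z,11t))\supset D(z_j,10r_j)$. Since $u(f^j(w))=f^j(F(w))-f^j(w)$, part (a) follows. If $|T_p(z)|<2$, then (b) follows from (a) and from (4.1) applied to $z_p$ and $z$.

Suppose instead that $|T_p(z_j)|<2$. Then $z_{j+p}=f^j(w)$ for a point $w$ with $w-z=(T_p(z_j)+O(\varepsilon))u(z)$. Put $v=F^{2d}(z)$. Applying $f^{2dq-j}$, we find
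$$f^p(v)=F^{2d}(w)=v+(w-z)+O(\varepsilon t).$$
This point lies in $D(z,20dt)$, so $u(f^p(v))=(1+O(\varepsilon))u(z)$. But also
$$u(f^p(v))=f^p(F(v))-f^p(v)=(1+O(\varepsilon))(f^p)'(z)u(z).$$
Therefore $(f^p)'(z)=1+O(\varepsilon)$. Now (4.1) gives
$$f^p(z)-z=f^p(v)-v+O(\varepsilon t)=w-z+O(\varepsilon t),$$
which proves (b). ∎

The errors in (b) could accumulate along a long orbit. The following exact invariant prevents this.

**Lemma 5.** *On the open set $S_p=\{z\in S:|T_p(z)|<2\}$ there is a locally constant function $\tau_p$ with $\tau_p=T_p+O(\varepsilon)$. If $z$ and $f(z)$ both lie in $S_p$, then $\tau_p(f(z))=\tau_p(z)$.*

*Proof.* Let $z\in S_p$ with $u(z)\ne0$. The sum of oriented line segments
$$\Gamma(z)=\sum_{j=0}^{q-1}[z_j,z_{j+p}]-\sum_{j=0}^{p-1}[z_j,z_{j+q}]$$
is a cycle, since both sums have boundary $\sum_{j<p}(z_{j+q}-z_j)$. By Lemma 4 it avoids the zeros of $u$. The integral of $dw/u(w)$ is $T_p(z)+O(\varepsilon)$ over each segment of the first sum, and $1+O(\varepsilon)$ over each segment of the second. So
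$$\tau_p(z)=\frac1q\Bigl(p+\int_{\Gamma(z)}\frac{dw}{u(w)}\Bigr)$$
equals $T_p(z)+O(\varepsilon)$. By Cauchy's theorem it is locally constant, and hence it extends across the isolated zeros of $u$.

The difference $\Gamma(f(z))-\Gamma(z)$ is the closed quadrilateral with vertices $z,z_q,z_{q+p},z_p$. It lies in $D(z,10|u(z)|)$, where $u$ has no zero. This proves the invariance when $u(z)\ne0$, and the remaining case follows by continuity. ∎

Define
$$W=\{x\in\Lambda\cap S:\ |u'(x)|\le\varepsilon^2\ \text{ and }\ |T_p(x)|\ge1/4\text{ for }0<p<q\}.$$
At points of $W$ the defining property of $S$ improves itself.

**Lemma 6.** *There is $Q(\varepsilon)$ such that the following holds for $q\ge Q(\varepsilon)$ and $x\in W$. We have $|u(x)|\le\varepsilon$. On the closed disk of radius $\varepsilon^{-4}|u(x)|$ about $x$, the maps $f,\dots,f^{q+1}$ have no poles, and*
$$|u'-u'(x)|\le\varepsilon^4,\qquad|f'/f'(x)-1|\le\varepsilon^4 .$$

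*Proof.* We may assume $t=|u(x)|>0$. Put $r_j=t|(f^j)'(x)|$ for $j\le2dq$. The map $f^q$ is injective on $D(x_j,r_j)$, whereas $f$ is not injective on $J$. So (2.1) shows that the $r_j$, including $r_0=t$, tend to $0$ uniformly as $q\to\infty$.

For $(2d-1)q\le i<j<2dq$, Lemma 4 gives
$$|x_j-x_i|=|T_{j-i}(x_i)|\,|u(x_i)|\ge r_i/5.$$
Fix a large $K$. The $q$ disks $D(x_j,Kr_j)$ with $j$ in this range then form a $CK^2$-sparse family. If $q$ is large in terms of $K$, Lemma 3 with $L=2d$ provides one such $j$ for which $Kr_j$ is safe for $(x,j)$.

Consider the pullbacks $\Omega_i$ for this pair. At most $2d-2$ of the sets $\Omega_i(Kr_j)$, $i<j$, contain a critical point. So there is $k\in\{0,\dots,2d-2\}$ such that none of those with $kq\le i<(k+1)q$ does. Then $f,\dots,f^q$ are univalent on $\Omega=\Omega_{kq}(Kr_j)$, and $f^{q+1}$ has no pole there.

By (4.1),
$$\Omega_{kq}(r_j)\supset F^k(D(x,t/2))\supset D(x_{kq},t/4).$$
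Lemma 1(b) with $\theta=1/K$ shows that the conformal radius of $\Omega$ at $x_{kq}$ is at least $t/(4\kappa(1/K))$. Since $|x_{kq}-x|\le3dt$, the domain $\Omega$ contains $D(x,Mt)$, where $M\to\infty$ as $K\to\infty$. For $K$ large in terms of $\varepsilon$, the distortion theorem gives both estimates. ∎

From now on $q\ge Q(\varepsilon)$. Lemma 6 has three consequences.

*First, $W$ is closed.* The two inequalities defining $W$ pass to a limit point $x$, so we need only check that $x\in S$. This is clear if $u(x)=0$. Otherwise the disk in the definition of $S$ lies in the disk of Lemma 6 about a nearby point of $W$, where $|u'|\le\varepsilon^2+\varepsilon^4$.

*Second,*
$$x\in W\ \Longrightarrow\ f(x)\in S\ \text{ and }\ u'(f(x))=u'(x)+O(\varepsilon^4).\tag{4.2}$$
This is clear if $t=|u(x)|=0$. Otherwise, for $w\in D(x,\varepsilon^{-3}t)$ we have
$$F'(f(w))=F'(w)\,f'(F(w))/f'(w)=F'(x)+O(\varepsilon^4).$$
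The image of this disk under $f$ contains the closed disk of radius $|u(f(x))|/\varepsilon$ about $f(x)$, and (4.2) follows.

*Third, there is an exact invariant close to $u'$.* Let $W_0=\{x\in W:|u'(x)|>\varepsilon^2/4\}$. For $x\in W_0$ we have $|u'/u'(x)-1|\le4\varepsilon^2$ on the disk of Lemma 6. So $u$ has exactly one zero $\zeta(x)$ in that disk, and $|\zeta(x)-x|\le5\varepsilon^{-2}|u(x)|$. Put $\mu(x)=u'(\zeta(x))$, so that
$$|\mu(x)-u'(x)|\le\varepsilon^4.$$
The function $\zeta$ is locally constant on $W_0$. This follows from uniqueness where $u(x)\ne0$, and from the isolation of the zeros of $u$ where $u(x)=0$. Hence $\mu$ is locally constant.

Suppose that $x$ and $f(x)$ both lie in $W_0$. Then $f(\zeta(x))$ is a zero of $u$ within $6\varepsilon^{-2}|u(f(x))|$ of $f(x)$, so it equals $\zeta(f(x))$. Points of one cycle have the same multiplier, and therefore $\mu(f(x))=\mu(x)$.

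*Proof of the Dichotomy Theorem.* Let $G$ be the set of $x\in W$ such that

(i) $|\tau_p(x)|\ge1/2$ for every $p$ with $x\in S_p$, and

(ii) $|\mu(x)|\le\varepsilon^2/2$ if $x\in W_0$.

At a point of $W$, condition (i) is automatic for those $p$ with $|T_p|\ge1$, and condition (ii) is automatic if $|u'|\le\varepsilon^2/3$. Conversely, on $G$ we have
$$|T_p|\ge1/2-O(\varepsilon),\qquad|u'|\le\varepsilon^2/2+\varepsilon^4.\tag{4.3}$$

*The set $G$ is closed.* Indeed, $W$ is closed, and (i) and (ii) fail on relatively open subsets of $W$.

*The set $G$ is open in $\Lambda$.* By (4.3) and the openness of $S$, the points of $\Lambda$ near $x\in G$ lie in $W$. Condition (i) persists by local constancy if $x\in S_p$, and otherwise it is automatic nearby. The same holds for (ii), according as $x\in W_0$ or not.

*We have $f(G)\subset G$.* Let $x\in G$ and $y=f(x)$. By (4.2) and (4.3), $y\in S$ and $|u'(y)|\le\varepsilon^2$. If $|T_p(y)|<1$, then $x\in S_p$ by Lemma 4(b). In that case $|\tau_p(y)|=|\tau_p(x)|\ge1/2$, and so $|T_p(y)|\ge1/4$. Thus $y$ lies in $W$ and satisfies (i). If $|u'(y)|>\varepsilon^2/3$, then $x\in W_0$ by (4.2), and $\mu(y)=\mu(x)$. So $y$ satisfies (ii).

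By Lemma 6, $|f^q(x)-x|\le\varepsilon$ on $G$. It remains to choose a large $q$ for which $G\ne\varnothing$, assuming that (1) fails.

Take a $\beta$-return $(\ell,\rho)$ at a point $y\in Y$, as in the Proposition. For a nonperiodic point $y'\in\mathbf C$ near $y$, choose $q\in\{1,\dots,\ell\}$ to minimize $|f^q(y')-y'|$. Some value of $q$ occurs for a sequence $y'\to y$, and we fix it. By continuity, $|u(y)|\le\beta\rho$ and $|T_p(y)|\ge1$ for $0<p<q$.

Put $v=f^q(y')-y'$ and $w=f^\ell(y')-y'$, so that $0<|v|\le|w|\le2\beta\rho$ when $y'$ is close to $y$. By the distortion theorem,
$$f^\ell(y'+v)=y'+w+(1+O(\beta))v,\qquad f^q(y'+w)=y'+v+(1+O(\beta))F'(y)w .$$
Both left sides equal $f^{q+\ell}(y')$. Hence $F'(y)=1+O(\beta)$.

As $\beta\to0$ we must have $q\to\infty$. Otherwise a limit of the points $y$ would be a parabolic periodic point in $Y$. Choose $\beta\le\varepsilon^4$ so small that $q>\max(Q(\varepsilon),1/\varepsilon)$. The distortion theorem gives $u'=O(\beta/\varepsilon)$ on the closed disk of radius $|u(y)|/\varepsilon$ about $y$. So $y\in W$, conditions (i) and (ii) are automatic at $y$, and $y\in G$. ∎

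*Proof of Theorem 1.* Let $G$ be as in (2). If $\Lambda$ is connected, then $G=\Lambda$.

Suppose that $\Lambda=\omega(x)$. Take disjoint neighborhoods $N_1$ of $G$ and $N_2$ of $\Lambda\setminus G$ with $f(N_1)\cap N_2=\varnothing$. The orbit of $x$ eventually stays in $N_1\cup N_2$ and visits $N_1$ infinitely often. So it eventually stays in $N_1$, and again $G=\Lambda$.

Letting $\varepsilon\to0$ gives the sequence $q_n$. If $x,y\in\Lambda$ and $f(x)=f(y)$, then $x=\lim f^{q_n}(x)=\lim f^{q_n}(y)=y$. ∎

## 5. Topology of the boundary of a basin

In this section distances are spherical. A set has *property S* if, for every $\varepsilon>0$, it is a finite union of connected sets of diameter less than $\varepsilon$. We use two classical facts.

* A simply connected domain in the sphere with property S has a locally connected boundary [W, Chapter VI, §4].
* A semialgebraic subset of the sphere has finitely many components, and each is semialgebraic and path connected [BCR, Chapter 2]. By cutting such a set with a fine grid, we see that it is a finite union of arbitrarily small path connected sets.

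*Proof of Theorem 2.* Let $U$ be a simply connected basin, and suppose that $\Lambda=\partial U$ contains no recurrent critical point. We show that $U$ has property S. After passing to an iterate, we may assume that the points of $P$ are fixed with multiplier $1$. All orbits in $U$ converge to a fixed point $a\in\overline U$.

*The map $f$ is shrinking along $\Lambda$.* If not, then $f^{q_n}\to\mathrm{id}$ uniformly on $\Lambda$ by Theorem 1. The Dirichlet problem is solvable in $U$, so there is a nonconstant function $h$ that is continuous on $\overline U$ and harmonic in $U$. By the maximum principle $h\circ f^{q_n}\to h$ in $U$. But $h\circ f^{q_n}\to h(a)$ there, a contradiction.

*An exhaustion.* If $a$ is attracting or superattracting, let $A_0$ be a small round disk about $a$. At each parabolic point take the attracting petals given by $\operatorname{Re}w>C-|\operatorname{Im}w|$. Here $w$ is the usual algebraic coordinate in which $f$ has the form $w\mapsto w+1+o(1)$. If $a$ is parabolic, let $A_0$ be the petal that lies in $U$. In either case, all the other attracting petals miss $U$.

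The sets $A_n=U\cap f^{-n}(A_0)$ are open and increase to $U$, and $\overline{A_n}\cap U\subset A_{n+1}$. Each is a union of components of $f^{-n}(A_0)$, so it is semialgebraic.

*Claim.* There are $N$, $r>0$ and $\varepsilon_n\to0$ with the following property. If $\gamma$ is a path in $U\setminus A_N$ of diameter at most $r$, then every lift of $\gamma$ to $U$ under $f^n$ has diameter at most $\varepsilon_n$.

Choose $s$ so small that, for $b\in P$, the map $f$ is injective on $D(b,s)$ and the image of this disk misses the other such disks. Require also that the iterates $g^k$ of the local inverse converge uniformly to $b$ on the compact part of $\overline{D(b,s)}$ outside the attracting petals. They are then equicontinuous there.

By compactness there is $r_0<s$ such that the components of $f^{-n}(D(y,2r_0))$ that meet $\Lambda$ shrink uniformly over all $y\in\Lambda$ with $\operatorname{dist}(y,P)\ge s/2$. Take $N$ so that $U\setminus A_N$ lies within $r_0/2$ of $\Lambda$. Lifts to $U$ of paths in $U\setminus A_N$ stay in $U\setminus A_N$.

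Suppose first that $\operatorname{diam}\gamma\le r_0$ and that $\gamma$ has a point at distance at least $s$ from $P$. Join that point to a nearest point $y\in\Lambda$ by a geodesic segment. The segment lies in $U$ except for its endpoint, so its lift ends on $\Lambda$. Thus the lift of $\gamma$ lies in a component of $f^{-n}(D(y,2r_0))$ that meets $\Lambda$. So the lifts of these paths shrink uniformly. It follows also that all their lifts are small when $\operatorname{diam}\gamma$ is small, since finitely many values of $n$ are handled by continuity.

Suppose next that $\gamma\subset D(b,s)$. As long as the successive lifts remain within $s$ of $P$, they are the paths $g^k(\gamma)$. Their diameters are uniformly small when $r$ is small, and tend uniformly to $0$ as $k\to\infty$. The same is then true of the first lift that does not remain there. For small $r$ the preceding paragraph applies to that lift. If $k$ is large, all later lifts are small. If $k$ is bounded, they become small after boundedly many further steps. This proves the Claim.

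*Property S.* For $z\in U\setminus A_N$, consider chains of consecutive paths in $U\setminus A_N$, each of diameter at most $r$, that join $z$ to $A_{N+1}\setminus A_N$. Let $\lambda(z)$ be the least number of paths in such a chain. It is finite, because a path in $U$ from $z$ to $A_N$ may be stopped at its first point in $\overline{A_N}$.

Choose $k$ with $\varepsilon_k\le r/2$. The set $A_{N+k+1}\setminus A_N$ is semialgebraic, so $\lambda$ has a finite bound $\lambda_0$ on it. For $z\in U\setminus A_{N+k}$, lift a minimal chain for $f^k(z)$, starting at $z$, and combine its pieces in pairs. The lifted chain ends in $A_{N+k+1}\setminus A_N$, so
$$\lambda(z)\le\lceil\lambda(f^k(z))/2\rceil+\lambda_0 .$$
Induction on the time that $z$ takes to enter $A_N$ gives $\lambda\le2\lambda_0+1$ everywhere.

Lifting once more, we see that every point of $U\setminus A_{N+n}$ is joined to $A_{N+n+1}$ by a path in $U$ of diameter at most $(2\lambda_0+1)\varepsilon_n$. Write $A_{N+n+1}$ as a finite union of small connected sets, and add to each of them all such paths that end in it. For large $n$ this expresses $U$ as a finite union of connected sets that are as small as we please. ∎

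Fatou asked whether three or more Fatou components of a rational map can have the same boundary, and so form Lakes of Wada (see [MRW]). Theorem 2 restricts the possibilities.

**Theorem 3.** *If the boundary of a basin $U$ is also the boundary of two other Fatou components, then it contains a recurrent critical point.*

*Proof.* The closure of either of the other components is a connected subset of the complement of $U$ that contains $\partial U$. So the complement of $U$ is connected, and $U$ is simply connected.

If $\partial U$ contained no recurrent critical point, it would be a locally connected continuum by Theorem 2. Each of its points would then be accessible from all three components. Joining three boundary points to a point in each component would embed the graph $K_{3,3}$ in the sphere, which is impossible. ∎

We do not settle Fatou's question for boundaries that contain a recurrent critical point.
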